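# The Eyring–Kramers law without a Gibbs measure

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove sharp asymptotics for the time that a small-noise stochastic evolution equation needs to leave a stable equilibrium through a saddle. The dimension may be infinite, the drift need not be a gradient, and the noise may be multiplicative and degenerate. The main assumption is that the optimal path is unique and nondegenerate. We deduce the formula predicted by Bouchet and Reygner, an Eyring–Kramers law for generic bistable diffusions, and sharp transition times for the fast transport equations of Cerrai and Paskal.

## 1. Introduction

Let $\tau$ be the lifetime of a metastable state under noise of size $\varepsilon$. Large deviation theory identifies $V=\lim\varepsilon^2\log\mathbb E\tau$. This is due to Freidlin and Wentzell [12] for diffusions, to Cerrai and Paskal [10] for reaction–diffusion equations with fast transport and boundary noise, and to Salins and Spiliopoulos [20] for non-gradient reaction–diffusion systems. These results leave a factor $e^{o(\varepsilon^{-2})}$ undetermined. An Eyring–Kramers law removes it: $\mathbb E\tau\sim\kappa^{-1}e^{V/\varepsilon^2}$. The best previous results of this kind are as follows.

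- **Gradient systems.** The law holds in finite dimension [8] and for several SPDEs [1, 3, 4]. Brooks and Di Gesù [9] give a general infinite-dimensional version for the spectral gap.
- **Non-reversible diffusions with an explicit Gibbs invariant measure.** These are treated in finite dimension in [5, 14, 15, 16].
- **Non-Gibbsian diffusions.** Le Peutrec, Michel and Nectoux [17] treat exit through a non-characteristic boundary in finite dimension, with additive noise and a smooth orthogonal decomposition of the drift. They leave the case of a saddle open. For that case there are formal predictions, by Maier and Stein [18] and by Bouchet and Reygner [6].

To our knowledge, no general Eyring–Kramers law through a saddle was known without a Gibbs measure, either in dimension at least two or for SPDEs. We prove such a law (Theorem 1) and show that it is stable under perturbations, including singular ones (Theorem 2). Theorems 3–5 are the applications named in the abstract.

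The proof uses neither an invariant measure nor regularity of the quasipotential. We condition the noise on a transition and represent it by Föllmer's drift [11], in the spirit of Boué and Dupuis [7]. A deterministic coercivity estimate then confines the transition to a region where a Gaussian computation is valid. That computation follows the finite-time Laplace method on Wiener space [2]; see [21] for its determinant form.

We do not treat competing or degenerate optimal paths, or equations that need renormalisation.

## 2. Setting and results

Let $W$ be a cylindrical Wiener process on a separable Hilbert space $U$. Let $E$ be a separable $L^q$ space with $2\le q<\infty$, for instance $\mathbb R^d$ or a Hilbert space. Suppose that $E$ is continuously embedded in a separable Banach space $\hat E$. We write $\gamma(U,\hat E)$ for the $\gamma$-radonifying operators, which are the Hilbert–Schmidt operators in the Hilbert case. We study mild solutions of the Itô equation
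$$dX=(AX+F(X))\,dt+\varepsilon G(X)\,dW.$$

**(A)** $A$ generates an exponentially stable $C_0$-semigroup $S(t)$ on $E$. For $t>0$ it extends to a semigroup of compact operators $\hat E\to E$ with norm at most $Ct^{-\alpha}e^{-ct}$, where $0\le\alpha<1/2$. The maps $F:E\to\hat E$ and $G:E\to\gamma(U,\hat E)$ are of class $C^4_b$.

For exit from a bounded set, with $q$ even, one can multiply $F$ and $G$ by a smooth cutoff. Polynomial nonlinearities are then allowed.

Put $\mathcal H=L^2(\mathbb R;U)$, with norm $\|\cdot\|$, and write $v^\theta_t=v_{t-\theta}$. A *trajectory* with control $v\in\mathcal H$ and bounded continuous error $z$ is a solution of
$$x_t=S(t-t_0)x^0+\int_{t_0}^tS(t-r)[F(x_r)+G(x_r)v_r]\,dr+z_t.\tag{2.1}$$
Its *energy* is $\frac12\|v\|^2$. An *orbit* is a trajectory with $v=0$ and $z=0$.

Let $a$ be an equilibrium whose linearised semigroup $R_a(t)$ is exponentially stable. Let $x^v$ be the unique trajectory on $\mathbb R$ with control $v$, no error, and limit $a$ at $-\infty$. Let $\tau$ be the exit time of $X$ from an open set $D$.

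**(H1)** The barrier $V=\inf\{\frac12\|v\|^2: x^v_t\not\to a\text{ as }t\to\infty\}$ is attained by a control $\psi$, unique up to time shifts. We call $\varphi=x^\psi$ the *instanton*.

**(H2)** $\varphi_t$ converges to a hyperbolic equilibrium $s$ with exactly one unstable direction. If $\lambda>0$ is the unstable eigenvalue and $\ell\in\hat E^*$ is a unit left eigenvector, then $G(s)^*\ell\ne0$.

**(H3)** $D$ contains $s$ and every $x^v$ of energy at most $V$. One branch of the unstable manifold of $s$ stays in $D$ and converges to $a$. The other leaves $\bar D$.

The standard example of $D$ is the complement of a ball around a second attractor.

### The prefactor

Put $B_ty=DF(\varphi_t)y+(DG(\varphi_t)y)\psi_t$. Let $R(t,r)$ be the evolution operator of $\dot y=(A+B_t)y$, and put
$$\mathcal Y_tw=\int_{-\infty}^tR(t,r)G(\varphi_r)w_r\,dr.$$
Section 3 shows that there is a unique bounded $p:\mathbb R\to\hat E^*$ with $p_r=R(t,r)^*p_t$ and $\psi=G(\varphi)^*p$. Define
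$$H_t(y,y)=\langle p_t,D^2F(\varphi_t)(y,y)+D^2G(\varphi_t)(y,y)\psi_t\rangle,\qquad \Theta_ty=(DG(\varphi_t)y)^*p_t,$$
$$\mathfrak q_1(w)=\tfrac12\int H_t(\mathcal Y_tw,\mathcal Y_tw)\,dt,\qquad \mathfrak q_2(w)=\int\langle\Theta_t\mathcal Y_tw,w_t\rangle\,dt,\qquad\mathfrak q=\mathfrak q_1+\mathfrak q_2.$$

Section 3 also shows that $\mathfrak q(w)=\frac12\langle\tilde Kw,w\rangle$ on $\psi^\perp$, with $\tilde K$ symmetric and Hilbert–Schmidt. The operator $I-\tilde K\ge0$ is the Hessian of the energy on paths from $a$ to $s$. Its kernel contains the time derivative $\dot\psi$.

**(H4)** The kernel of $I-\tilde K$ is one-dimensional.

Let $K$ be the restriction of $\tilde K$ to $\mathcal H_0=\{\psi,\dot\psi\}^\perp$. Let $(\chi_i)$ be an orthonormal basis of $\mathcal H$ with $\chi_1=\psi/\|\psi\|$ and $\chi_2=\dot\psi/\|\dot\psi\|$. Define
$$\boxed{\ \kappa=\frac{\|\dot\psi\|}{2\pi\|\psi\|}\,\frac{e^{\mathfrak m}}{\sqrt{\det_2(I-K)}}\ },\qquad \mathfrak m=\sum_{i\ge3}\mathfrak q_1(\chi_i)-\mathfrak q_2(\chi_1)-\mathfrak q_2(\chi_2).$$
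Here $\det_2(I-K)=\prod(1-k_j)e^{k_j}$, the product running over the eigenvalues of $K$. For additive noise, the second factor in $\kappa$ is $\det(I-K)^{-1/2}$.

To control the mean of $\tau$ we must also exclude deeper traps.

**(H5)** Every orbit that stays in $\bar D$ converges to $a$ or to $s$.

**Theorem 1.** *Assume (A) and (H1)–(H4). Suppose that the orbit of $X_0=x$ stays in $D$ and converges to $a$. Then, as $\varepsilon\to0$, $\kappa e^{-V/\varepsilon^2}\tau$ converges in law to an exponential variable of mean one. If (H5) also holds, then*
$$\mathbb E_x\tau=(1+o(1))\,\kappa^{-1}e^{V/\varepsilon^2}.$$
*Both statements are uniform for $x$ near $a$.*

### Perturbations

Say that systems $\Sigma_n=(S_n,F_n,G_n)$ *converge* to $\Sigma=(S,F,G)$ if:

- all of them satisfy (A) with common constants;
- $S_n(t)\to S(t)$ in $\mathcal L(\hat E,E)$ for each $t>0$;
- $F_n\to F$ and $G_n\to G$ in $C_b^4$.

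For the limit only, we allow $S(0)$ to be a projection other than the identity. The hypotheses, and Sections 3 and 4, use only (2.1) and apply to such a limit.

**Theorem 2.** *Let $\Sigma_n\to\Sigma$, where $\Sigma$ satisfies (H1)–(H4). For large $n$, $\Sigma_n$ satisfies (H1)–(H4) with the same $D$. Moreover $V_n\to V$ and $\kappa_n\to\kappa$. The exponential law for $\Sigma_n$ holds uniformly in large $n$ and in $x$ near $a$. If $\Sigma$ satisfies (H5), the same is true of the asymptotics of the mean.*

### Finite dimension

Let $E=\hat E=\mathbb R^d$, $b(x)=Ax+F(x)$ and $\Lambda=GG^*$.

**Theorem 3 (the Bouchet–Reygner formula).** *Assume (A), (H1)–(H3) and $\Lambda>0$. Suppose that near $\varphi(\mathbb R)$ there is a $C^3$ function $\mathcal V$ with*
$$\langle b,\nabla\mathcal V\rangle+\tfrac12|G^*\nabla\mathcal V|^2=0,\qquad\psi=(G^*\nabla\mathcal V)(\varphi).$$
*Suppose that $\nabla^2\mathcal V(\varphi_t)$ has invertible limits $\mathsf P_a$ at $-\infty$ and $\mathsf P_s$ at $+\infty$. Then (H4) holds, and*
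$$\kappa=\frac\lambda{2\pi}\sqrt{\frac{\det\mathsf P_a}{|\det\mathsf P_s|}}\,\exp\Big(-\int_{-\infty}^\infty\mathsf F(\varphi_t)\,dt\Big),\qquad\mathsf F=\operatorname{div}(b+\Lambda\nabla\mathcal V)-\tfrac12\operatorname{tr}(\Lambda\nabla^2\mathcal V).$$

The assumptions on $\mathcal V$ express the smoothness and nondegeneracy of the quasipotential assumed in [6].

Call $b$ *bistable* if it has the following three properties. It has two linearly stable equilibria $a,a'$. It has a hyperbolic saddle $s$ of index one whose unstable branches converge to $a$ and $a'$. Finally, $s$ is the only bounded complete orbit outside the two basins.

**Theorem 4 (genericity).** *Let $b$ be bistable and as in (A), and let $U=\mathbb R^d$. Let $D$ be the complement of a closed ball centred at $a'$ and contained in its basin. Among the $G\in C^4_b$ with bounded inverse, (H1)–(H5) hold on an open dense set.*

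### Fast transport

Let $\mathcal O\subset\mathbb R^d$ be a smooth bounded domain. Let $\mathcal L$ be a uniformly elliptic second order operator with smooth coefficients and no zeroth order term. It need not be symmetric. Fix $\vartheta\in[0,1]$. The equation of [10] is
$$\partial_tu=\nu^{-1}\mathcal Lu+f(\xi,u)+\varepsilon(1-\vartheta)g(\xi,u)\,\partial_tw^{Q_1},\qquad\partial_{\mathbf n}u=\nu\varepsilon\vartheta\,g_\partial(\xi)\,\partial_tw^{Q_2}\ \text{ on }\partial\mathcal O.$$
Here $\partial_{\mathbf n}$ is the conormal derivative, and the two noises are independent with covariances $Q_1,Q_2$.

We need more regularity than [10]. We assume that $g_\partial$ is bounded, and that $f+u$ and $g$ are bounded with five bounded derivatives in $u$. For $d=1$ the covariances may be any bounded operators, so white noise is allowed. For $d\ge2$ they have continuous kernels.

Let $m$ be the invariant probability density of $\mathcal L$ with conormal reflection. For $x\in\mathbb R$ put
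$$\bar f(x)=\int f(\xi,x)m\,d\xi,\qquad\Lambda(x)=(1-\vartheta)^2\|Q_1^{1/2}[g(\cdot,x)m]\|^2_{L^2(\mathcal O)}+\vartheta^2\|Q_2^{1/2}[g_\partial m]\|^2_{L^2(\partial\mathcal O)}.$$

**Theorem 5.** *Suppose that $\Lambda>0$ and that $\bar f$ has exactly three zeros $a<s<a'$, all simple. Let $u_0$ be bounded with $\int u_0m<s$. Let $\tau$ be the hitting time of a small closed $L^2$ ball around $a'$. For each small fixed $\nu$ we have $\mathbb E\tau\sim\kappa_\nu^{-1}e^{V_\nu/\varepsilon^2}$. As $\nu,\varepsilon\to0$ at any relative speed,*
$$\mathbb E\tau\sim\frac{2\pi}{\sqrt{|\bar f'(a)|\,\bar f'(s)}}\sqrt{\frac{\Lambda(s)}{\Lambda(a)}}\;e^{V_\nu/\varepsilon^2},\qquad V_\nu=-2\int_a^s\frac{\bar f}{\Lambda}\,dx+\nu V_1+o(\nu),$$
*with $V_1$ given by (8.1). In both regimes $\tau/\mathbb E\tau$ is asymptotically exponential.*

Thus the averaged one-dimensional equation gives the correct mean lifetime when $\nu=o(\varepsilon^2)$. If $V_1\ne0$, it does so only then.

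## 3. Linear theory

We use three standard consequences of (A). A trajectory restarted at a later time $t'$ is again a trajectory, with error $z_t-S(t-t')z_{t'}$.

**Stability.** If $|x^0-a|+\|v\|+\|z\|_\infty$ is small, variation of constants around $a$ gives
$$|x_t-a|\le C\big(e^{-c(t-t_0)}|x^0-a|+\|v1_{[t_0,t]}\|+\|z\|_\infty\big).\tag{3.1}$$

**Compactness.** Consider trajectories with bounded starting points, bounded controls and errors tending to zero. After arbitrary time shifts, a subsequence converges locally uniformly after the starting time. The limit is a trajectory without error, and its control is the weak limit of the controls. This follows from the Arzelà–Ascoli theorem, because $S(t)$ is compact and $\|S(t)\|_{\hat E\to E}$ is square integrable.

**Gaussian tails.** If $\Psi$ is predictable, $\|\Psi\|_{\gamma(U,\hat E)}\le1$ and $T\ge1$, then
$$\mathbb P\Big(\sup_{t\le T}\Big|\int_0^tS(t-r)\Psi_r\,dW_r\Big|>h\Big)\le CTe^{-ch^2}.\tag{3.2}$$
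At a single time the factor $T$ can be omitted. Indeed, the $j$-th moment Burkholder inequality in $E$ has constant $C\sqrt j$ [22]. The factorisation formula, with exponent in $(0,\frac12-\alpha)$, then bounds the $j$-th moment of the supremum by $T(C\sqrt j)^j$ for large $j$.

**Lemma 1.** *Up to a scalar, there is a unique nonzero bounded $p$ with $p_r=R(t,r)^*p_t$. We have $p_t/|p_t|\to\pm\ell$ as $t\to\infty$. After a shift of the time origin there is $\omega>0$ such that*
$$|p_t|\le Ce^{-\omega|t|},\qquad ce^{0.9\lambda(t-r)}\le|p_r|/|p_t|\le Ce^{1.1\lambda(t-r)}\quad(0\le r\le t).\tag{3.3}$$
*Let $y_t=S(t-t_0)y^0+\int_{t_0}^tS(t-r)(B_ry_r+f_r)\,dr+z_t$ with $t_0\le0$, and put $k(t)=t^{-\alpha}e^{-\omega t}$. Then*
$$\langle p_t,y_t-z_t\rangle=\langle p_{t_0},y^0\rangle+\int_{t_0}^t\langle p,f+Bz\rangle\,dr,\tag{3.4}$$
$$|y_t|\le C\Big(e^{-\omega(t-t_0)}|y^0|+\|z\|_\infty+\int_{t_0}^tk(t-r)|f_r|\,dr+1_{t\ge0}\frac{|\langle p_t,y_t\rangle|}{|p_t|}\Big).\tag{3.5}$$
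*For $f\in L^2+L^\infty$, the solution on $\mathbb R$ that is bounded at $-\infty$ is bounded on $\mathbb R$ if and only if $\int\langle p,f+Bz\rangle=0$.*

*Proof.* Since $\psi\in L^2$ and $\alpha<1/2$, we have $\|R(t,r)\|_{\hat E\to E}\le C(t-r)^{-\alpha}$ for $t-r\le2$. Also, $R(t+1,t)$ converges in norm to $R_a(1)$ at $-\infty$ and to $R_s(1)$ at $+\infty$.

We use the roughness of exponential dichotomies [13, §7.6]. It says that a sequence of operators uniformly close to a hyperbolic operator has an exponential dichotomy, with nearby projections and rates. After a time shift, $R$ therefore has a dichotomy on $[0,\infty)$. Its unstable projections $P_t$ have rank one and converge to that of $R_s$. Likewise $R$ is exponentially stable on $(-\infty,0]$. With $P_t=0$ for $t<0$, we get
$$\|(I-P_t)R(t,r)\|_{\hat E\to E}\le Ck(t-r)\qquad(r<t).\tag{3.6}$$

Let $p$ be the adjoint solution that annihilates $\ker P_t$ for $t\ge0$. Every bounded adjoint solution does so. Then $p_t/|p_t|\to\pm\ell$ and $|p_t|/|p_{t+1}|\to e^\lambda$, which gives (3.3).

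Now $y_t-z_t=R(t,t_0)y^0+\int_{t_0}^tR(t,r)(f+Bz)\,dr$. Applying $p_t$ gives (3.4), and applying $I-P_t$ gives (3.5). The last assertion follows because $\int_t^\infty|\langle p,f+Bz\rangle|=O(|p_t|)$. ∎

**Lemma 2.** *One can normalise $p$ so that $\psi=G(\varphi)^*p$. On $\psi^\perp$, the form $\mathfrak q_1$ is trace class and $\mathfrak q_2$ is Hilbert–Schmidt, and their truncations to $[-t,t]$ converge in these norms. The integral $\mathfrak q_2(\chi_1)$ converges. Finally, $I-\tilde K\ge0$, $\psi\in H^1(\mathbb R;U)$ and $\tilde K\dot\psi=\dot\psi$.*

*Proof.* Put $n=G(\varphi)^*p$, which is nonzero by (H2). Write $\mathcal Sf(t)=\int_{-\infty}^tS(t-r)f_r\,dr$. The map
$$\Phi(x,v)=x-\mathcal S[F(x)+G(x)v]$$
is $C^3$ from $C_b(\mathbb R;E)\times\mathcal H$ to $C_b(\mathbb R;E)$. By Lemma 1, its derivative at $(\varphi,\psi)$ is an isomorphism on $C_b\times\mathbb Rn$. So its nearby zeros form a $C^3$ graph
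$$x(w),\qquad v(w)=\psi+w+h(w)n,\qquad w\perp n,$$
with $h(w)=O(\|w\|^2)$ and $x(w)=\varphi+\mathcal Yw+O(\|w\|^2)$.

By (3.1), $x(w)=x^{v(w)}$, and this trajectory does not converge to $a$. Hence $J(w)=\frac12\|v(w)\|^2$ is minimal at $0$, and $\psi$ is a multiple of $n$. Normalise $p$ so that $\psi=n$, and choose the sign of $\ell$ so that $p_t/|p_t|\to\ell$. In particular $\psi$ is bounded.

The boundedness criterion, applied to $x(w)-\varphi$, gives $h(w)\|\psi\|^2=-\mathfrak q(w)+O(\|w\|^3)$. Thus
$$J(w)=V+\tfrac12\|w\|^2-\mathfrak q(w)+O(\|w\|^3),$$
and $I-\tilde K\ge0$.

Let $\Pi$ be the orthogonal projection onto $\psi^\perp$. By (3.6), $(I-P_t)\mathcal Y_t$ is bounded in $\gamma(\mathcal H,E)$. So is the rank one operator $P_t\mathcal Y_t\Pi$, because $\langle p_t,\mathcal Y_tw\rangle=-\int_t^\infty\langle\psi,w\rangle$ for $w\perp\psi$. On $\psi^\perp$, the trace norm of $\mathfrak q_1$ and the squared Hilbert–Schmidt norm of $\mathfrak q_2$ are bounded respectively by
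$$\int\|H_t\|\,\|\mathcal Y_t\Pi\|_\gamma^2\,dt\qquad\text{and}\qquad\int\|\Theta_t\|^2\|\mathcal Y_t\Pi\|_\gamma^2\,dt.$$
Both integrands decay exponentially, since $\|H_t\|+\|\Theta_t\|\le C|p_t|$. So does the integrand of $\mathfrak q_2(\chi_1)$, since $|p_t||\mathcal Y_t\chi_1|\le C$.

For small $\theta$, the shift $\psi^\theta$ lies on the graph and minimises $J$. Hence $\Delta=\psi^\theta-\psi$ satisfies
$$\Delta=\tilde K\Pi\Delta+O(\|\Delta\|^2).\tag{3.7}$$
Approximate $\tilde K\Pi$ within $1/2$ in norm by a finite sum $\sum\langle\cdot,f_i\rangle f_i'$ with $f_i\in H^1$. Then
$$\|\Delta\|\le C\sum|\langle\psi,f_i^{-\theta}-f_i\rangle|\le C|\theta|.$$
So $\psi\in H^1$. Dividing (3.7) by $\theta$ gives $\tilde K\dot\psi=\dot\psi$. ∎

## 4. Deterministic estimates

Fix a small $\delta>0$ such that the $2\delta$-neighbourhood of $\varphi(\mathbb R)$ lies in $D$. Constants written $C,c$ in this section do not depend on $\delta$. Put $\mathcal B=\{|x-a|\le\delta^2\}$.

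Given $L>0$, the *escape time* of a trajectory started in $\mathcal B$ is
$$\sigma=\inf\{t:\ x_t\notin D,\ \text{ or }\ x_r\notin\mathcal B\text{ for all }r\in[t-L,t]\}.$$
The trajectory *escapes* if $\sigma<\infty$.

We work with sequences of trajectories along which $L\to\infty$, and we suppress the index. All assertions hold for large indices. A *tube sequence* starts in $\mathcal B$ at times $t_0\le-L$, has controls $v=\psi+w$, and satisfies
$$\mu:=\|w\|+\|z\|_\infty+e^{-\omega L/8}\to0.$$
For a tube sequence put
$$y=x-\varphi,\qquad\rho=\min\big(L/2,\ \inf\{t:|y_t|\ge\delta\}\big),\qquad\zeta=\langle p_\rho,y_\rho\rangle.$$
Then $y$ solves the linear equation of Lemma 1 with $f=G(\varphi)w+f'$, where $|f'|\le C(|y|^2+|y||w|)$.

**Lemma 3.** *For a tube sequence, $\rho\to\infty$ and $x_t\in\mathcal B$ for $t_0+O(1)\le t\le-O(1)$. With $\beta=|\zeta|/|p_\rho|\le C\delta$, we have on $[t_0,\rho]$*
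$$|y_t|\le C\big(e^{-\omega(t-t_0)/2}+\mu+\beta e^{-2\lambda(\rho-t)/3}\big),\tag{4.1}$$
$$|p_t||y_t|^2\le C\mu^2e^{-c|t|}+C\delta|\zeta|e^{-c(\rho-t)}.\tag{4.2}$$
*If $\rho<L/2$ then $|p_\rho|\le C|\zeta|/\delta$. If $\rho=L/2$ then $|p_\rho|+|\zeta|\le C\mu^4$.*

*Proof.* Estimate (3.1) controls $x$ up to a large fixed negative time. By compactness, $y\to0$ locally uniformly. This gives the first sentence.

For $0\le t\le\rho$, (3.3) and (3.4) give
$$\frac{|\langle p_t,y_t\rangle|}{|p_t|}\le C\Big(\beta e^{-0.9\lambda(\rho-t)}+\|z\|_\infty+\int_t^\rho e^{-0.9\lambda(r-t)}|f_r|\,dr\Big).$$
Insert this into (3.5) and use $|f|\le C(|w|+\delta|y|)$. Let $\phi_t$ be the bracket in (4.1). Both integral operators map $\phi$ and $|w|$ to functions at most $C\phi$. Hence $\sup|y|/\phi\le C+C\delta\sup|y|/\phi$, which proves (4.1) for small $\delta$.

Estimate (4.2) follows from (4.1) and (3.3), since $4/3>1.1$. If $\rho<L/2$, then (4.1) at $t=\rho$ gives $\beta\ge c\delta$. The case $\rho=L/2$ follows from (3.3). ∎

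Put $N=\int_{t_0}^\rho\langle p,f'\rangle\,dt$. Lemma 3 and (3.4) give, for every $t_1\ge0$,
$$\int_{[t_0,\rho]\setminus[-t_1,t_1]}|\langle p,f'\rangle|\,dt\le Ce^{-ct_1}\mu^2+C\delta|\zeta|,\tag{4.3}$$
$$\langle\psi,w\rangle=\zeta-N+O(\|z\|_\infty)+o(\mu^2+|\zeta|).\tag{4.4}$$

**Lemma 4 (the sign of $\zeta$ decides).** *For a tube sequence, $\sigma\in[0,3L/2]\cup\{\infty\}$. Suppose that $\rho<L/2$. If $\zeta>0$, then $\sigma$ is the exit time from $D$ and $\sigma\le\rho+O(1)$. If $\zeta<0$, then $\sigma=\infty$.*

*Proof.* Lemma 3 gives $\sigma\ge0$. If $\sigma>3L/2$, the trajectory visits $\mathcal B$ during $[L/2,3L/2]$. The remaining control is then $o(1)$, so by (3.1) it never escapes.

Suppose that $\rho<L/2$. Every subsequential limit of $x_{\rho+\cdot}$ is a complete orbit $\bar x$ with $|\bar x_t-s|\le\delta$ for $t\le0$, and with equality at $t=0$. It is therefore a branch of the unstable manifold. The branch is determined by the sign of $\ell(\bar x_0-s)=\lim\zeta/|p_\rho|$.

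To identify the two branches, take $x^v$ with $v=(1-h)\psi$ and $h\downarrow0$. By (H1) it converges to $a$, so we can choose $L$ with $\rho<L/2$ and $\mu\le Ch$. Then (4.3) and (4.4) give
$$-h\|\psi\|^2=\zeta+O(\delta|\zeta|+h^2),$$
so $\zeta<0$. These trajectories stay in $D$ by (H3). Hence the negative branch stays in $\bar D$, and it is the branch that converges to $a$. The positive branch leaves $\bar D$. The conclusions follow from locally uniform convergence and (3.1). ∎

**Lemma 5 (coercivity).** *Suppose that a tube sequence escapes. Put $\eta^2=\|w\|^2+|\zeta|$, and assume that*
$$\|z\|_\infty+e^{-\omega L/8}+|\langle w,\dot\psi\rangle|=o(\eta).$$
*Then $\frac12\|w\|^2+\zeta-N\ge c\eta^2$.*

*Proof.* We have $\eta\to0$ and $\mu\le2\eta$. By (4.3) and (4.4), $\langle w,\psi\rangle=o(\eta)$. So $w=w^0+o(\eta)$ with $w^0\in\mathcal H_0$.

Fix $t_1$. By (3.3), $\beta e^{-2\lambda\rho/3}\le C|\zeta|^{1/2}$. Thus (4.1) gives $|y_t|\le C_{t_1}\eta+Ce^{-\omega(t-t_0)/2}$ for $t\le t_1$. Variation of constants then gives $y=\mathcal Yw^0+o(\eta)$ on $[-t_1,t_1]$. Taylor's formula reads
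$$\langle p,f'\rangle=\tfrac12H(y,y)+\langle\Theta y,w\rangle+O(|y|^3+|y|^2|w|).\tag{4.5}$$
Use (4.5) on $[-t_1,t_1]$ and (4.3) outside, and let $t_1\to\infty$. This gives
$$N\le\mathfrak q(w^0)+C\delta|\zeta|+o(\eta^2).$$
By (H4), $\mathfrak q(w^0)\le(\frac12-c)\|w^0\|^2$. Since the trajectory escapes, Lemmas 3 and 4 give $\zeta\ge-C\mu^4$. The claim follows for small $\delta$. ∎

**Lemma 6 (nearly optimal escapes).** *Consider escaping trajectories with $L\to\infty$, $x^0\to a$, $\|z\|_\infty\to0$ and energy at most $V+o(1)$. Extend their controls by zero before the starting time. Then $\inf_\theta\|v-\psi^\theta\|\to0$.*

*Proof.* Extend each trajectory by a constant to earlier times. It remains a trajectory with error $o(1)$. Put the time origin at the first time that $|x-a|=\delta^2$.

Along a subsequence, $v\rightharpoonup\bar v$ and $x\to x^{\bar v}$ locally uniformly. By (3.1), $\bar v$ spends at least a fixed energy $c_0>0$ before time $0$.

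If $x^{\bar v}$ does not converge to $a$, then (H1) shows that $\bar v$ is a shift of $\psi$. The norms then converge, so $v\to\bar v$ strongly, as required.

Otherwise $x^{\bar v}$ converges to $a$, and by (H3) it stays in a compact subset of $D$. So there are times $t'\to\infty$, with $t'<L$, at which the trajectories have not escaped and are $o(1)$ from $a$. Restarted at $t'$, they satisfy the assumptions with $V-c_0$ in place of $V$. Repeat the argument. The first alternative is now impossible, and each repetition uses energy $c_0$. After finitely many steps this is a contradiction. ∎

## 5. Proof of Theorem 1

Put $L=\log^2(1/\varepsilon)$ and $T=L^2$. Then $e^{-cL}$ is smaller than every power of $\varepsilon$. Let $\sigma$ be the escape time of $X$.

**Proposition 7.** *Let $\mathcal E=\{u<\sigma\le u+T\}$. Uniformly in $x\in\mathcal B$ and $u\in[T-L,T]$,*
$$\mathbb P_x(\mathcal E)\sim\mathbb P_x(\mathcal E,\ \sigma=\tau)\sim T\kappa e^{-V/\varepsilon^2}.$$

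### 5.1 Preliminaries

Take $W$ two-sided and write $W(f)=\int\langle f,dW\rangle$. To assign a time to a transition, let $\theta^*$ be the almost surely unique maximiser of $W(\psi^\theta)$ over the grid $\varepsilon\mathbb Z\cap[0,3T]$. Put $I=[u-2L,u+T+1]$.

When studying the event $\{\theta^*=\theta\}$, we move the time origin to $\theta$, so that $t_0=-\theta$. With this origin define
$$Z=\varepsilon^{-1}W(\psi)-2V/\varepsilon^2,\qquad d_j=(\psi^{j\varepsilon}-\psi)/\varepsilon.$$
Then $\theta^*=\theta$ means that $W(d_j)\le0$ for all $j$ in the range of the grid. We have
$$\langle d_j,\psi\rangle=-\tfrac\varepsilon2\|d_j\|^2,\qquad d_j\to-j\dot\psi,\qquad\|d_j\|\ge c\min(|j|,\varepsilon^{-1}).\tag{5.1}$$

We use measures under which $dW=d\hat W+\varepsilon^{-1}v\,dt$, where $\hat W$ is a Wiener process and $v=\psi+w$. Then $X$ is a trajectory with control $v$ and error
$$z_t=\varepsilon\int_{t_0}^tS(t-r)G(X_r)\,d\hat W_r.$$
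We switch this noise off after a duration $3T$, which does not affect $\mathcal E$.

By the stochastic Fubini theorem, the terms containing $z$ in (3.4) add up to $\varepsilon\int_{t_0}^t\langle G(X)^*p,d\hat W\rangle$. For $\theta\in I$ define
$$M=\hat W(\psi)-\int_{t_0}^\rho\langle G(X)^*p,d\hat W\rangle.$$
Along sample paths forming a tube sequence, (4.4) sharpens to
$$\varepsilon^2Z=\langle\psi,w\rangle+\varepsilon\hat W(\psi)=\zeta-N+\varepsilon M+O(\mu^4+|p_\rho|\|w\|).\tag{5.2}$$
The variable $M$ is the terminal value of a martingale. Its integrand is $O(|p||y|)$ on $[t_0,\rho]$ and equals $\psi$ elsewhere. By Lemma 3, $\langle M\rangle\le C(\mu^2+|\zeta|)$. We also use the exponential martingale inequality
$$\mathbb P(|M|>r_1\langle M\rangle+r_2)\le2e^{-2r_1r_2}.\tag{5.3}$$

### 5.2 Localisation by entropy

For a grid point $\theta$, let $\mathcal E'=\mathcal E\cap\{\theta^*=\theta\}$ if $\theta\notin I$, and let $\mathcal E'=\mathcal E\cap\{\theta^*=\theta,\ |Z|>L^4\}$ if $\theta\in I$. We claim that
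$$\mathbb P_x(\mathcal E')\le e^{-V/\varepsilon^2-L}.\tag{5.4}$$

Let $\mathbb Q=\mathbb P_x(\cdot\mid\mathcal E')$. By martingale representation and Girsanov's theorem, $dW=d\hat W+\varepsilon^{-1}v\,dt$ under $\mathbb Q$ for some predictable $v$. The logarithm of the density process is
$$\varepsilon^{-1}\int^t\langle v,d\hat W\rangle+\tfrac12\varepsilon^{-2}\int^t|v|^2,$$
and it is at most $-\log\mathbb P_x(\mathcal E')$. Stopping and taking expectations gives
$$\tfrac12\mathbb E_{\mathbb Q}\|v\|^2\le-\varepsilon^2\log\mathbb P_x(\mathcal E').$$

By (3.2) and (5.3), the following bounds hold outside an event of $\mathbb Q$-probability $O(e^{-2L})$:

- $\|z\|_\infty\le\varepsilon L$;
- $|\hat W(f)|\le L$ for $f=d_{\pm1}$ and for every grid shift $f$ of $\psi$;
- $\varepsilon|M|\le\langle M\rangle/L+\varepsilon^2L^2$, if $\theta\in I$.

It suffices to show that, for small $\varepsilon$, these bounds and $\mathcal E'$ imply
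$$\tfrac12\|v\|^2+\varepsilon\hat W(\psi)\ge V+2\varepsilon^2L.\tag{5.5}$$
Indeed, $\hat W(\psi)$ has mean zero, and the exceptional event lowers the expectation by at most $Ce^{-L}$. So (5.5) gives (5.4).

Suppose that (5.5) fails along a sequence of sample paths with $\varepsilon\to0$. Then the energy is at most $V+o(1)$.

*The paths form a tube sequence.* Use the original time origin for the moment. Some interval of length $2L$ in $[L,T-L]$ carries energy $O(1/L)$. Since $\sigma>T-L$, the path visits $\mathcal B$ in the first half of this interval. By (3.1) it is $o(1)$ from $a$ at the end of the interval.

Apply Lemma 6 from that time. The later part of the control uses all the energy up to $o(1)$, so $\|v-\psi^{\theta'}\|\to0$ for some $\theta'\ge L$. Lemma 4 gives $\sigma-\theta'\in[0,3L/2]$.

Uniformly over grid points $r$ we have $\varepsilon W(\psi^r)=\langle\psi^r,\psi^{\theta'}\rangle+o(1)$. Therefore $\theta=\theta^*=\theta'+o(1)$. It follows that $\theta\in I$ and that, with origin $\theta$, the paths form a tube sequence. By the definition of $\mathcal E'$, $|Z|>L^4$.

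*Coercivity applies.* We have $\mu\le\|w\|+2\varepsilon L$. Thus (5.2) and (4.3) give $\varepsilon^2L^4\le C\eta^2+C\varepsilon^2L^2$, and so $\eta\ge c\varepsilon L^2$.

The inequalities $W(d_{\pm1})\le0$ give $\langle d_{\pm1},w\rangle\le C\varepsilon L$. By (5.1), $\langle\dot\psi,w\rangle=o(\eta)$. Lemma 5 and (5.2) now yield
$$\tfrac12\|v\|^2+\varepsilon\hat W(\psi)=V+\tfrac12\|w\|^2+\zeta-N+o(\eta^2)\ge V+c\varepsilon^2L^4.$$
This contradicts the failure of (5.5), and proves (5.4).

### 5.3 Reduction to a Gaussian event

Fix a grid point $\theta\in I$. Let $\hat{\mathbb P}$ be the Cameron–Martin shift with $v=\psi$, so that
$$d\mathbb P=e^{-V/\varepsilon^2-Z}\,d\hat{\mathbb P},\qquad Z=\hat W(\psi)/\varepsilon.$$
We work on $\{|Z|\le L^4\}$. There we may discard events of $\hat{\mathbb P}$-probability $O(e^{-L^5})$, because they contribute $o(\varepsilon)e^{-V/\varepsilon^2}$. All bounds below hold outside such events.

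Put $t_1=L^{1/4}$. Then $e^{ct_1}$ exceeds every power of $L$, and $e^{Ct_1}=\varepsilon^{-o(1)}$. Define
$$Y_t=\int_{-\infty}^tR(t,r)G(\varphi_r)\,d\hat W_r,\qquad\mathcal Q=\int_{-t_1}^{t_1}\Big(\tfrac12H_t(Y_t,Y_t)\,dt+\langle\Theta_tY_t,d\hat W_t\rangle\Big).$$

By (3.2), $\mu\le2\varepsilon L^3$. On $[t_0,0]$ the last term of (3.5) is absent, so the proof of (4.1) gives $|y|\le C\mu$ on $[-L,0]$. Gronwall's inequality then gives $|y|\le\varepsilon e^{Ct_1}$ on $[-L,t_1]$. In particular $\rho>t_1$.

On $[-L,t_1]$, the difference $y-\varepsilon Y$ solves the linear equation of Lemma 1. Its initial value is $O(\varepsilon L^3)$, its forcing is $O(|y|^2)$, and its error is
$$\varepsilon\int_{-L}^tS(t-r)[G(X_r)-G(\varphi_r)]\,d\hat W_r.$$
Apply (3.2), stopping the integrand when the bound on $y$ fails. We obtain $|y-\varepsilon Y|\le\varepsilon^2e^{Ct_1}$ on $[-t_1,t_1]$. By (4.5) and (5.3), the contribution of $[-t_1,t_1]$ to $N-\varepsilon M$ is $\varepsilon^2\mathcal Q+O(\varepsilon^3e^{Ct_1})$.

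The rest of $N$ is bounded by (4.3). By Lemma 3, the rest $M'$ of $M$ satisfies $\langle M'\rangle\le Ce^{-ct_1}(\mu^2+|\zeta|/\delta)$. By (5.3), $\varepsilon|M'|\le L^7\langle M'\rangle+\varepsilon^2L^{-2}$. Inserting these bounds into (5.2) gives
$$\big|\zeta/\varepsilon^2-(Z+\mathcal Q)\big|\le\tfrac12|\zeta|/\varepsilon^2+1/L.$$

If $|Z+\mathcal Q|\ge2/L$, then $\zeta$ has the sign of $Z+\mathcal Q$, and $|\zeta|\ge\varepsilon^2/(2L)\gg\mu^4$. In particular $\rho<L/2$. Lemma 4 gives
$$Z+\mathcal Q\ge2/L\ \Rightarrow\ \sigma=\tau\in[0,L],\qquad Z+\mathcal Q\le-2/L\ \Rightarrow\ \text{no escape}.\tag{5.6}$$

### 5.4 The Gaussian integral

Put $g_i=\hat W(\chi_i)$ and $W^\circ(f)=\hat W(\Pi f)$. The field $W^\circ$ is independent of $g_1=\varepsilon Z/\|\psi\|$. Let $\mathcal Q^\circ$ be the value of the quadratic polynomial $\mathcal Q$ at $g_1=0$. Since $|g_1|\le C\varepsilon L^4$, we have $|\mathcal Q-\mathcal Q^\circ|\le\varepsilon e^{Ct_1}\le1/L$.

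By (5.1), the event $\{\theta^*=\theta\}$ lies between the two events
$$\mathcal C_\pm=\{W^\circ(d_j)\le\tfrac12(1\pm\varepsilon)\|d_j\|^2\text{ for all }j\}.$$
The density of $Z$ on $[-L^4,L^4]$ is $(1+o(1))\varepsilon/(\sqrt{2\pi}\|\psi\|)$. We integrate $e^{-Z}$ over $Z\ge-\mathcal Q^\circ\mp3/L$. After division by $\varepsilon e^{-V/\varepsilon^2}/(\sqrt{2\pi}\|\psi\|)$, the probabilities of the events
$$\{\theta^*=\theta,\ |Z|\le L^4,\ Z+\mathcal Q\ge\pm2/L\}\tag{5.7}$$
are asymptotically bounded above and below, respectively, by
$$\hat{\mathbb E}[e^{\mathcal Q^\circ};\mathcal C_+]\qquad\text{and}\qquad\hat{\mathbb E}[e^{\min(\mathcal Q^\circ,L^4)};\mathcal C_-].\tag{5.8}$$

*Limit of the exponent.* For a symmetric Hilbert–Schmidt operator $K'$, write $I_2(K')=\sum K'_{ij}(g_ig_j-1_{i=j})$. If the spectrum of $K'$ lies below $1$, diagonalisation gives $\mathbb Ee^{I_2(K')/2}=\det_2(I-K')^{-1/2}$.

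Let $\mathfrak q_1',\mathfrak q_2'$ be the forms truncated to $[-t_1,t_1]$, and write their sum as $\frac12\langle K'\cdot,\cdot\rangle$. The Itô integral has mean zero, so $\mathcal Q=\frac12I_2(K')+\sum_{i\ge1}\mathfrak q_1'(\chi_i)$. Hence
$$\mathcal Q^\circ=\tfrac12I_2(\Pi K'\Pi)+\sum_{i\ge2}\mathfrak q_1'(\chi_i)-\mathfrak q_2'(\chi_1).$$
By Lemma 2 and $\mathfrak q(\chi_2)=\frac12$,
$$\mathcal Q^\circ\to\tfrac12g_2^2+\tfrac12I_2(K)+\mathfrak m\quad\text{in }L^2.\tag{5.9}$$

*Limit of the events.* For fixed $j$, the constraint in $\mathcal C_\pm$ converges to $-jg_2\le\frac12j^2\|\dot\psi\|$. The constraints with $|j|>j_0$ fail with total probability at most $Ce^{-cj_0^2}+o(1)$, by (5.1). So $1_{\mathcal C_\pm}$ converges in probability to the indicator of $\{|g_2|\le\|\dot\psi\|/2\}$.

*Uniform integrability.* On $\mathcal C_+$, the constraints $j=\pm1$ give $\frac12g_2^2\le C+W^\circ(e_+)^2+W^\circ(e_-)^2$, where $e_\pm$ are deterministic and $\|e_\pm\|\to0$. Hence on $\mathcal C_+$,
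$$\mathcal Q^\circ\le C+\mathcal Q^\circ-\tfrac12g_2^2+W^\circ(e_+)^2+W^\circ(e_-)^2=O(1)+\tfrac12I_2(K'').$$
Here $K''\to K$ in Hilbert–Schmidt norm, where $K$ is extended by zero. By (H4), $e^{I_2(K'')/2}$ is bounded in $L^r$ for some $r>1$.

Both expectations in (5.8) therefore converge to
$$\frac{\|\dot\psi\|}{\sqrt{2\pi}}\,e^{\mathfrak m}\det{}_2(I-K)^{-1/2}.$$
So each event (5.7) has probability $(1+o(1))\varepsilon\kappa e^{-V/\varepsilon^2}$, uniformly in $\theta\in I$.

For the upper bound in Proposition 7, sum over the grid points of $I$ and use (5.4) and (5.6). For the lower bound, sum over the grid points of $(u,u+T-L]$ and use (5.6). Both sets have $(1+o(1))T/\varepsilon$ points. This proves Proposition 7. ∎

### 5.5 The exponential law

Let $x\in\mathcal B$. Put $\pi_j=\mathbb P_x(\sigma>jT)$ and $r=T\kappa e^{-V/\varepsilon^2}$. By (3.1) and (3.2), $\pi_1\to1$.

For $j\ge1$, let $t'$ be the first visit to $\mathcal B$ at or after time $(j-1)T$. The event $\{t'\le(j-1)T+L,\ \sigma>t'\}$ contains $\{\sigma>jT\}$ and is contained in $\{\sigma>(j-1)T\}$. The strong Markov property at $t'$ and Proposition 7 give, uniformly in $j$,
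$$(1-o(1))\,r\pi_j\le\pi_j-\pi_{j+1}\le(1+o(1))\,r\pi_{j-1}.$$
By induction $\pi_{j+1}\ge(1-4r)\pi_j$. It follows that $\pi_{j+1}/\pi_j=1-(1+o(1))r$, which is the exponential law for $\sigma$.

The same argument shows that $\mathbb P_x(jT<\sigma\le(j+1)T,\ \sigma\ne\tau)=o(\pi_j-\pi_{j+1})$. Summing over $j$ gives $\mathbb P_x(\sigma\ne\tau)\to0$.

From any starting point as in the theorem, $X$ reaches $\mathcal B$ in bounded time and before $\tau$, with probability tending to one. This proves the first assertion of Theorem 1.

### 5.6 The mean

Assume (H5). From every point, a control of arbitrarily small energy leads into the interior of $\mathcal B$ or out of $\bar D$. Only orbits converging to $s$ need an argument. Starting at $s$, apply the control $hG(s)^*\ell$ for unit time. The displacement is $O(h)$, and its $\ell$-component is at least $ch$. For small $h$ the endpoint is therefore off the local stable manifold, and its orbit follows one of the unstable branches. The same control works from points near $s$.

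At time $1$, the orbits from a bounded set lie in a compact set. So finitely many controls of energy less than $V/4$ suffice for that set, and they tolerate small errors. By Girsanov's theorem and Cauchy–Schwarz, $X$ hits $\mathcal B\cup D^c$ within a fixed time with probability at least $\frac12e^{-V/(2\varepsilon^2)}$, uniformly on bounded sets.

We also have $|X_t|\le Ce^{-ct}|x|+C+|z_t|$. By (3.2), from a bounded set of starting points, $X_t$ lies outside a large fixed ball with probability at most $e^{-V/\varepsilon^2}$ for each $t$. Repeating the attempts, $X$ hits $\mathcal B\cup D^c$ by time $e^{3V/(4\varepsilon^2)}$ with probability $1-o(1)$.

Put $t_*=C_*e^{V/\varepsilon^2}$. By §5.5, $\mathbb P_x(\tau>t_*)\le e^{-\kappa C_*}+o(1)$ uniformly on bounded sets. For large $C_*$ and small $\varepsilon$ this gives
$$\mathbb E_x[(1+|X_{t_*}|);\ \tau>t_*]\le\tfrac12(1+|x|)\qquad\text{for all }x.$$
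For large $|x|$ this follows from the bound on $|X_t|$, and for the other $x$ from Cauchy–Schwarz. Hence $\mathbb P_x(\tau>jt_*)\le2^{-j}(1+|x|)$. So $e^{-V/\varepsilon^2}\tau$ is uniformly integrable, and Theorem 1 follows. ∎

## 6. Proof of Theorem 2

By dominated convergence, $S_n\to S$ in $L^1\cap L^2((0,\infty);\mathcal L(\hat E,E))$. So, from one time unit after its start, a $\Sigma_n$-trajectory with bounded data is a $\Sigma$-trajectory with an extra error $o(1)$.

The hyperbolic equilibria persist as $a_n\to a$ and $s_n\to s$. Their spectral projections and local unstable manifolds converge, and (3.1) holds with uniform constants. This gives the spectral and noise conditions in (H2) and the condition on the branches in (H3).

**A local instanton.** The maps $\Phi_n$ converge to $\Phi$ in $C^3$ on bounded sets. So their zeros near $(\varphi,\psi)$ form graphs over $\psi^\perp$, whose energies $J_n$ converge to $J$ in $C^2$. By (H4), $J_n$ restricted to $\mathcal H_0$ has a local minimiser tending to $0$.

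Call the corresponding zero $(\varphi_n,\psi_n)$, and put $V_n=\frac12\|\psi_n\|^2$. By hyperbolicity, $\varphi_n$ runs from $a_n$ to $s_n$. By the intermediate value theorem, every nearby zero has a small time shift whose control is orthogonal to $\dot\psi$. So $\psi_n$ minimises the energy among all nearby zeros. This local minimality is all that Lemma 2 uses.

**Uniform constants.** We have $R_n(t+1,t)\to R(t+1,t)$ uniformly in $t$. So Lemma 1 holds with uniform constants. Also $p_n\to p$ pointwise, and $p_{n,t}/|p_{n,t}|\to\ell$ as $n,t\to\infty$. By dominated convergence in the bounds of Lemma 2, the two forms converge in trace and Hilbert–Schmidt norm, and $\mathfrak q_2(\chi_1)$ converges. In particular (H4) holds with a uniform gap.

The argument after (3.7) bounds $(\psi_n^\theta-\psi_n)/\theta$ uniformly. As $n\to\infty$ and $\theta\to0$, these quotients converge weakly to $-\dot\psi$. By (3.7) and the compactness of $\tilde K$, they converge strongly. Thus $\dot\psi_n\to\dot\psi$ and $\kappa_n\to\kappa$, and (5.1) holds in the joint limit.

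Lemmas 3–6 now hold for sequences whose $n$-th member is a $\Sigma_n$-trajectory, compared with $(\varphi_n,\psi_n)$. Their estimates use only the uniform constants above, and every limit extracted in their proofs is a $\Sigma$-trajectory.

**Global minimality.** Suppose that for infinitely many $n$ there is a control $v$, not a shift of $\psi_n$, with energy at most $V_n$, whose $\Sigma_n$-trajectory leaves $D$ or fails to converge to $a_n$. This trajectory escapes for every $L$.

By Lemma 6, after an optimal shift we have $w=v-\psi_n\to0$, with $w\ne0$ and $w\perp\dot\psi_n$. Choose $L$ so that $e^{-\omega L/8}=o(\|w\|)$. Then (4.4) and Lemma 5 give $\frac12\|v\|^2-V_n\ge c\eta^2>0$, a contradiction. This proves (H1) and (H3) for large $n$.

**The asymptotics.** Sections 5.1–5.5 use only (3.1), (3.2), (5.1) and Lemmas 1–6. They therefore apply along any sequence with $n\to\infty$ and $\varepsilon\to0$. For bounded $n$, use Theorem 1. The finitely many controls chosen in §5.6 for $\Sigma$ tolerate small errors, so they work for all large $n$. This gives the asserted uniformity. ∎

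## 7. Finite dimension

### Proof of Theorem 3

Put $\mathsf P_t=\nabla^2\mathcal V(\varphi_t)$, $\hat B=A+B$ and $\Xi=\Theta+G^*\mathsf P$. Then $\mathsf M=\hat B+G\Xi$ is the Jacobian of $b+\Lambda\nabla\mathcal V$ along $\varphi$. Differentiating the Hamilton–Jacobi equation twice gives
$$\langle\dot{\mathsf P}y,y\rangle+2\langle\mathsf Py,\hat By\rangle+H(y,y)+|\Xi y|^2=0.\tag{7.1}$$
At either end this becomes $\mathsf P\hat B+\hat B^*\mathsf P+\mathsf P\Lambda\mathsf P=0$, so that $\mathsf M=-\mathsf P^{-1}\hat B^*\mathsf P$. Three consequences follow:

- $\mathsf P_a^{-1}$ is the limiting covariance of $Y_t$ as $t\to-\infty$.
- $\langle\ell,\mathsf P_s^{-1}\ell\rangle=-|G(s)^*\ell|^2/(2\lambda)$.
- $\mathsf P_s>0$ on $\ker\ell$, since $\langle\mathsf P_sy,y\rangle$ strictly decreases along the linear flow at $s$.

**Nondegeneracy.** For $w\perp\psi$, the path $y=\mathcal Yw$ vanishes at $\pm\infty$. Integrating $\frac d{dt}\langle\mathsf Py,y\rangle$ and using (7.1) gives $\|w\|^2-2\mathfrak q(w)=\|w-\Xi y\|^2$. So a null vector solves $\dot y=\mathsf My$. The limit of $\mathsf M$ at $+\infty$ is hyperbolic with exactly one stable eigenvalue. This proves (H4).

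**Splitting at time $t$.** Write $\mathcal Q_J$ for the integral defining $\mathcal Q$, taken over a time set $J$ and driven by $W$. Inside an expectation, a Dirac mass $\delta_0$ of Gaussian linear functionals means conditioning them to vanish and multiplying by their density at zero.

By (5.9), under the weight $e^{\mathcal Q_{\mathbb R}}\delta_0(W(\psi))$ the coordinate $g_2$ is distributed as a multiple of Lebesgue measure. Hence, whenever $\langle f,\dot\psi\rangle\ne0$,
$$\kappa=|\langle f,\dot\psi\rangle|\;\mathbb E\big[e^{\mathcal Q_{\mathbb R}}\delta_0(W(\psi))\delta_0(W(f))\big].$$
Take $f=\psi1_{\le t}$. Then $W(f)=\langle p_t,Y_t\rangle$ and $\langle f,\dot\psi\rangle=\frac12|\psi_t|^2$. The Markov property gives
$$\kappa=\frac{|\psi_t|^2}{2\sqrt{2\pi}\,\|\psi1_{>t}\|}\int\varrho_t(y)\,j_t(y)\,\delta_0(\langle p_t,y\rangle)\,dy,\tag{7.2}$$
where
$$\varrho_t(y)\,dy=\mathbb E[e^{\mathcal Q_{\le t}};Y_t\in dy],\qquad j_t(y)=\mathbb E[e^{\mathcal Q_{>t}}\mid Y_t=y,\ W(\psi1_{>t})=0].$$

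**The future.** Let $y\in\ker p_t$, and apply the bounds of Lemma 2 on $(t,\infty)$. Under the conditioning, $\mathcal Q_{>t}$ is a Gaussian polynomial of degree two. Its quadratic, linear and constant parts have sizes $O(|p_t|)$, $O(|p_t||y|)$ and $O(|p_t|(1+|y|^2))$. Hence $j_t(y)=e^{o(1)(1+|y|^2)}$ as $t\to\infty$.

**The past.** Put $c_a=(2\pi)^{-d/2}\sqrt{\det\mathsf P_a}$ and $\phi_t(y)=e^{\langle\mathsf P_ty,y\rangle/2}\varrho_t(y)$. The same bounds on $(-\infty,r]$ give $\phi_r(y)=c_ae^{o(1)(1+|y|^2)}$ as $r\to-\infty$. Itô's formula and (7.1) give
$$\mathcal Q_{[r,t]}+\tfrac12\langle\mathsf PY,Y\rangle\Big|_r^t=\int_r^t\langle\Xi Y,dW\rangle-\tfrac12\int_r^t|\Xi Y|^2+\tfrac12\int_r^t\operatorname{tr}(\Lambda\mathsf P).$$
By Girsanov's theorem, the first two terms on the right change the equation for $Y$ to $dY=\mathsf MY\,dt+G\,dW$. Its flow has Jacobian $e^{\int\operatorname{tr}\mathsf M}$. Thus
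$$\phi_t(y)=e^{-\int_r^t\mathsf F(\varphi)}\,\mathbb E\phi_r(\tilde Y_r),$$
where $\tilde Y_r$ is the inverse flow applied to $y$. This Gaussian vector has bounded mean and covariance as $r\to-\infty$, because $-\mathsf M$ is stable there. So $\phi_t(y)=c_ae^{-\int_{-\infty}^t\mathsf F(\varphi)}$.

**The limit.** Let $t\to\infty$ in (7.2). We have $|\psi_t|\sim|p_t||G(s)^*\ell|$ and $\|\psi1_{>t}\|\sim|\psi_t|/\sqrt{2\lambda}$. Also
$$\int e^{-\langle\mathsf P_sy,y\rangle/2}\delta_0(\langle\ell,y\rangle)\,dy=\frac{(2\pi)^{(d-1)/2}\sqrt{2\lambda}}{\sqrt{|\det\mathsf P_s|}\;|G(s)^*\ell|}.$$
Substitution proves both the convergence of the improper integral of $\mathsf F$ and the formula. ∎

### Proof of Theorem 4

By compactness, (3.1) and bistability, every trajectory without error converges to $a$, $a'$ or $s$. This gives (H5).

Convergence to $a'$ is an open condition on $v$. So if $x^v$ enters the basin of $a'$, truncating $v$ and scaling it down slightly shows that its energy exceeds $V$. This gives (H3).

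The proof of Lemma 6, applied to a minimising sequence, produces a minimiser. Every minimiser ends at $s$, so (H2) holds for it. Openness follows from Theorem 2. It remains to obtain uniqueness and (H4) by a small perturbation of $G$.

By Lemma 2, every minimiser solves Hamilton's equations for $\langle p,b\rangle+\frac12|G^*p|^2$, and its control $G^*p$ never vanishes. If two minimisers meet, splicing them gives another minimiser. Its momentum is continuous, so the two agree up to a shift. In particular a minimiser is injective. It also avoids $a$ and $s$, since otherwise part of its control could be discarded.

Fix a minimiser $\varphi$, with time origin chosen so that $\dot\varphi_0\ne0$. Let $\Gamma$ be the closure of its range. Near $\varphi_0$, $\Gamma$ is an embedded $C^4$ arc. Choose $\phi\in C_b^4$ such that $\phi\ge0$, its zero set is $\Gamma$, and $\ker D^2\phi(\varphi_0)=\mathbb R\dot\varphi_0$. For $h>0$ put $G_h=(1+h\phi)^{-1/2}G$.

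*Uniqueness.* A path with $G$-control $v$ has $G_h$-energy $\frac12\int(1+h\phi(x))|v|^2$. So a $G_h$-minimiser is a $G$-minimiser contained in $\Gamma$. It is therefore a shift of $\varphi$.

*Nondegeneracy.* With $y=\mathcal Yw$, the Hessian for $G_h$ is the Hessian for $G$ plus
$$\frac h2\int D^2\phi(\varphi)(y,y)\,|\psi|^2\,dt.$$
A null vector is therefore null for $G$ and has $y_0\in\mathbb R\dot\varphi_0$. Subtracting a multiple of $\dot\varphi=\mathcal Y\dot\psi$, we may assume that $y_0=0$.

Then $y1_{t<0}$ and $y1_{t>0}$ are both admissible variations. Their Hessian values for $G$ are nonnegative and sum to zero, so both are null vectors. Testing against compactly supported variations shows that a null vector solves the linear second order Jacobi equation. Each of the two vanishes on a half-line, so $y=0$.

Thus (H1) and (H4) hold for every $h>0$, and $G_h\to G$ as $h\to0$. ∎

## 8. Proof of Theorem 5

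**Assumption (A).** Take $q$ large and $1-1/q<2\alpha<1$, and let $q'$ be the conjugate exponent. Put
$$E=L^q(\mathcal O),\qquad\hat E=H^{2\alpha,q'}(\mathcal O)^*,\qquad U=L^2(\mathcal O)\oplus L^2(\partial\mathcal O).$$
The Sobolev and trace theorems embed $L^{q/5}(\mathcal O)$ and $L^q(\partial\mathcal O)$ in $\hat E$. By Green's formula, the boundary term in the mild equation of [10] is a source term given by the second embedding. The equation therefore has our form, with
$$S_\nu(t)=e^{-t}e^{t\mathcal L/\nu},\qquad F(u)=f(\cdot,u)+u,$$
$$G(u)(v_1,v_2)=(1-\vartheta)g(\cdot,u)Q_1^{1/2}v_1+\vartheta g_\partial Q_2^{1/2}v_2.$$

The two composition maps are $C^4_b$ from $L^q$ to $L^{q/5}$. If the covariances have continuous kernels, the square function description of $\gamma$-norms in Lebesgue spaces gives the required bounds on $G$.

For $d=1$, multiplication by $\phi$, as a map from $L^2$ to $\hat E$, has $\gamma$-norm at most
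$$C\|\mathsf J^2*\phi^2\|_{q/2}^{1/2}\le C\|\phi\|_{q/5}.$$
Here $\mathsf J$ is the Bessel kernel of order $2\alpha$, which is $O(|\xi|^{2\alpha-1})$, and we used Young's inequality. This covers white noise.

Put $\Pi_0u=\int um$. Parabolic regularity and the spectral gap of reflected diffusion give
$$\|e^{t\mathcal L}-\Pi_0\|_{\hat E\to E}\le Ct^{-\alpha}e^{-ct}.$$
So (A) holds uniformly for $\nu\le1$. The systems converge to the system $\Sigma_0$ with $S_0(t)=e^{-t}\Pi_0$.

**The limit system.** Trajectories of $\Sigma_0$ without error are constant in space. They solve $\dot x=\bar f(x)+\langle\bar G(x),v\rangle$, where $\bar G=G^*m$ and $|\bar G|^2=\Lambda$. With $\mathcal V(x)=-2\int_a^x\bar f/\Lambda$ we have
$$\tfrac12|v|^2=\tfrac d{dt}\mathcal V(x)+\tfrac12|v-\mathcal V'(x)\bar G(x)|^2.$$
So $V_0=\mathcal V(s)$, and the instanton is the solution of $\dot\varphi=-\bar f(\varphi)$ from $a$ to $s$. Hypotheses (H1)–(H3) and (H5) follow.

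Theorem 3 applies to this one-dimensional system, with $\mathsf F(\varphi)=\frac d{dt}\log\Lambda(\varphi)$. It gives (H4) and
$$\kappa_0=\frac1{2\pi}\sqrt{|\bar f'(a)|\,\bar f'(s)\,\Lambda(a)/\Lambda(s)}.$$

For small $\nu$, with probability tending to one as $\varepsilon\to0$, the solution from $u_0$ reaches $\mathcal B$ in bounded time while $\Pi_0u$ stays below $s$. Theorem 2 and the tail bound of §5.6 now give all the assertions except the expansion of $V_\nu$.

**The barrier.** In the implicit function argument of Lemma 2 for $\Sigma_0$, solve $\Phi(x,v)=z$ for small $z\in C_b$. The boundedness criterion of Lemma 1 gives
$$\tfrac12\|v\|^2=J(w)-\int\langle p,Bz\rangle\,dt+O\big(\|z\|_\infty(\|z\|_\infty+\|w\|)\big).$$
A zero of $\Phi_\nu$ solves this equation with $z=(\mathcal S_\nu-\mathcal S_0)[F(x)+G(x)v]$.

Put $\mathcal R=\int_0^\infty(e^{t\mathcal L}-\Pi_0)\,dt$. Suppose that $(x,v)\to(\varphi,\psi)$ as $\nu\to0$, with $v$ uniformly bounded. Then $z/\nu$ is uniformly bounded and converges in $L^1_{\rm loc}$ to $\mathcal R[F(\varphi)+G(\varphi)\psi]$.

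Apply this to the instanton of $\Sigma_\nu$ and use $J\ge V_0$ to get a lower bound on $V_\nu$. Apply it to the zero with $w=0$ to get the matching upper bound. Hence $V_\nu=V_0+\nu V_1+o(\nu)$, where
$$V_1=-\int_{\mathbb R}\mathcal V'(\varphi_t)\,\big\langle m,\ B_t\mathcal R[F(\varphi_t)+G(\varphi_t)\psi_t]\big\rangle\,dt.\tag{8.1}$$
This completes the proof. ∎

The coefficient $V_1$ need not vanish. For $\mathcal L=\partial_\xi^2$ on $(0,1)$, with $g=1$, $Q_1=I$ and $\vartheta=0$, formula (8.1) gives
$$V_1=\langle f(\cdot,a),\mathcal Rf(\cdot,a)\rangle-\langle f(\cdot,s),\mathcal Rf(\cdot,s)\rangle.$$
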